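\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\tw}{\operatorname{tw}}

\title{A 2-Approximation Algorithm for Treewidth\\ in Truly Linear FPT Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the dependence on $k$ in 2-approximating treewidth can be made additive.
For a graph with $n$ vertices and $m$ edges and an integer $k$, our algorithm runs in time $\OO(n+m)+2^{k^{\OO(1)}}$ and finds an elimination ordering of width at most $2k+1$, or reports correctly that the treewidth exceeds $k$.
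Korhonen [FOCS 2021] obtained this width in time $2^{\OO(k)}n$, while the width known to be attainable in time $\OO(n+m)$ was $2^{\OO(k)}$ [Korhonen, Lokshtanov, and Saurabh, 2026].
The same method gives width $2k+1$ in time $9^k k^{\OO(1)}n$, lowering the base from $81$, and a constant-factor approximation in time $\OO(c^k n)$ for every $c>1$.
\end{abstract}

\section{Introduction}

Most algorithms for graphs of small treewidth begin by computing a tree decomposition, and they inherit both its width and the time spent on finding it.
A standard choice for this step is the algorithm of Korhonen~\cite{Kor21}, which for an $n$-vertex graph of treewidth at most $k$ finds a decomposition of width at most $2k+1$ in time $2^{\OO(k)}n$.
Although this is linear for fixed $k$, an exponential price is paid at every vertex of the graph.

Table~\ref{tab:history} lists the results closest to ours.
Bodlaender~\cite{Bod96} computes optimal decompositions in linear time for fixed $k$, and Korhonen and Lokshtanov~\cite{KL23} improved the dependence on $k$ at the expense of the dependence on $n$.
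Bodlaender et al.~\cite{BDD16} gave the first constant-factor approximation in time $2^{\OO(k)}n$.
For ratio~2, Belbasi, F\"urer, and Kumar~\cite{BFK24} reduced Korhonen's factor $2^{10.8k}$ to $81^kk^{\OO(1)}$.

Bumpus et al.~\cite{BDE26} proposed the stricter goal of \emph{truly linear FPT} time, meaning $\OO(n+m)+f(k)$ for a graph with $m$ edges, where the hidden constant does not depend on $k$.
Korhonen, Lokshtanov, and Saurabh~\cite{KLS26} then found a decomposition of width $2^{\OO(k)}$ in time $\OO(n+m)$.
They also compute the value of the treewidth in truly linear FPT time.
That algorithm returns no decomposition, and its additive term comes from tabulating all graphs on $2^{\OO(k)}$ vertices.

We obtain Korhonen's width in truly linear FPT time.

\begin{theorem}\label{thm:main}
Given a graph $G$ with $n$ vertices and $m$ edges and an integer $k$, one can in deterministic time $\OO(n+m)+2^{k^{\OO(1)}}$ compute an elimination ordering of $G$ of width at most $2k+1$ or conclude that $\tw(G)>k$.
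\end{theorem}

In particular, for some constant $\delta>0$ the running time is $\OO(n+m)$ throughout the range $k\le(\log n)^\delta$.
An elimination ordering is a compact encoding of a tree decomposition of the same width, and the bags can be written out in $\OO(kn)$ further time.
Under the small set expansion conjecture, the additive term cannot be polynomial in $k$~\cite{WAPL14}.

When $k$ is large compared to $n$, a multiplicative bound is preferable, and we improve this bound as well.

\begin{theorem}\label{thm:nine}
Given an $n$-vertex graph $G$ and an integer $k$, one can in deterministic time $9^kk^{\OO(1)}n$ compute a tree decomposition of $G$ of width at most $2k+1$ or conclude that $\tw(G)>k$.
\end{theorem}

Korhonen~\cite[Section~6]{Kor21} asked for a constant-factor approximation in time $c^kn$ with a small constant $c$.
Any $c>1$ is possible.

\begin{theorem}\label{thm:tradeoff}
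Fix $\varepsilon\in(0,1/2)$.
Given an $n$-vertex graph $G$ and an integer $k$, one can in deterministic time $2^{\varepsilon k}k^{\OO(1)}n$ compute a tree decomposition of $G$ of width $\OO(k\log(1/\varepsilon))$ or conclude that $\tw(G)>k$.
\end{theorem}

\begin{table}[t]
\centering
\caption{Width and running time guarantees on graphs of treewidth at most $k$.}\label{tab:history}
\medskip
\begin{tabular}{|c|c|c|}
\hline
Reference & Width & Time\\
\hline
Bodlaender~\cite{Bod96} & $k$ & $2^{\OO(k^3)}n$\\
Bodlaender et al.~\cite{BDD16} & $5k+4$ & $2^{\OO(k)}n$\\
Fomin et al.~\cite{FLS18} & $\OO(k^2)$ & $\OO(k^7n\log n)$\\
Korhonen~\cite{Kor21} & $2k+1$ & $\OO(2^{10.8k}n)$\\
Korhonen and Lokshtanov~\cite{KL23} & $k$ & $2^{\OO(k^2)}n^4$\\
Belbasi, F\"urer, and Kumar~\cite{BFK24} & $2k+1$ & $81^kk^{\OO(1)}n$\\
Korhonen, Lokshtanov, and Saurabh~\cite{KLS26} & $2^{\OO(k)}$ & $\OO(n+m)$\\
\hline
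Theorem~\ref{thm:main} & $2k+1$ & $\OO(n+m)+2^{k^{\OO(1)}}$\\
Theorem~\ref{thm:nine} & $2k+1$ & $9^kk^{\OO(1)}n$\\
Theorem~\ref{thm:tradeoff} & $\OO(k\log(1/\varepsilon))$ & $2^{\varepsilon k}k^{\OO(1)}n$\\
\hline
\end{tabular}
\end{table}

\paragraph{Outline of the algorithm}
We use the improvement operation of Korhonen~\cite{Kor21}, which goes back to Bellenbaum and Diestel~\cite{BD02}.
It removes a large bag by cutting the graph into three parts and restricting the decomposition to each part.
In~\cite{Kor21}, both the dynamic programming tables and the number of edits per vertex are exponential in $k$.
We replace the tables by the cut sparsifiers of Kratsch and Wahlstr\"om~\cite{KW20}.
We bound the edits by counting the pairs of vertices that share a bag.
This count only works when no bag is contained in another, so we cannot keep the tree binary, and we bound its degree by preprocessing the graph instead.
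The problem is thereby reduced to $k^{\OO(1)}n$ questions about graphs on $k^{\OO(1)}$ vertices, and all possible answers can be tabulated.

To remove the remaining factor $k^{\OO(1)}$, we follow~\cite{KLS26} in contracting the graph, cutting it into small pieces, and handling each piece by a table lookup.
Our pieces have polynomial rather than exponential size.
The main difficulty is to join their decompositions without losing width, and two observations resolve it.
First, a graph of treewidth $k$ with a small boundary has a decomposition in which one bag contains the boundary and all others have size at most $2k+2$.
We can therefore start with only one large bag per piece.
Second, an improvement with a separator of size at most $k+1$ never increases the total amount by which the bag sizes exceed $2k+2$.
Hence the number of improvements is governed by the number of pieces, and not by their size.

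Section~\ref{sec:prelim} collects the tools we use, and Section~\ref{sec:comp} describes the preprocessing.
The improvement operation is analyzed in Section~\ref{sec:improve} and implemented in Section~\ref{sec:impl}.
Section~\ref{sec:linear} proves Theorem~\ref{thm:main}, and Section~\ref{sec:base} proves Theorems~\ref{thm:nine} and~\ref{thm:tradeoff}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For a vertex set $C$, we write $N(C)$ for the set of its neighbors outside $C$, and $N[C]=C\cup N(C)$.
Components are vertex sets.
We assume $k\ge2$, since smaller values amount to recognizing forests, and $m\le kn$, since otherwise $\tw(G)>k$.
As in~\cite{KLS26}, we work on a word RAM whose words have at least $\log n$ bits.

\subsection{Tree decompositions and elimination orderings}
A \emph{tree decomposition} of $G$ is a tree with a bag $B_t\subseteq V(G)$ at each node $t$, such that every edge lies in a bag and the nodes containing any given vertex form a non-empty subtree.
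Its width is the maximum bag size minus one, and $\tw(G)$ is the minimum width.
Every clique lies in a bag.
In a rooted decomposition, the \emph{adhesion} $A_t$ is the intersection of $B_t$ with the bag of the parent (empty at the root), and $V_t$ is the union of the bags in the subtree of $t$.

A decomposition is \emph{reduced} if no bag is contained in an adjacent bag, or equivalently in any other bag.
It then has at most $n$ nodes.
A rooted decomposition with bags of size at most $w$ can be reduced in $w^{\OO(1)}$ time per node.
First contract every node whose bag is contained in that of its parent.
Then contract every node whose bag is contained in that of a child into one such child.

To \emph{eliminate} a vertex is to make its neighborhood a clique and delete it.
The width of an \emph{elimination ordering} of $V(G)$ is the largest degree of a vertex at the time of its elimination.
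Listing the sets $B_t\setminus A_t$ of a rooted decomposition, children before parents, gives an ordering of no larger width.
By choosing the root suitably, we can make it end with any given clique.

Conversely, given an ordering, let $D_v$ be the component of $v$ in the graph induced by $v$ and the earlier vertices.
The neighborhood of $v$ at its elimination is $N(D_v)$.
In the \emph{elimination forest}, the parent of $v$ is the first vertex of $N(D_v)$.
The sets $D_u$ of the children $u$ of $v$ are the components of $G[D_v\setminus\{v\}]$, and $N(D_u)\subseteq N(D_v)\cup\{v\}$.
The bags $N(D_v)\cup\{v\}$ form a tree decomposition once the roots are joined, and for width less than $w$ they are computed bottom-up in time $\OO(wn)$.

\subsection{Colorings and sparsifiers}
A \emph{coloring} of a graph $H$ is a map $\chi\colon V(H)\to\{0,1,2,3\}$ such that no edge joins two different non-zero colors.
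Its \emph{cost} is the size of its \emph{zero set} $\chi^{-1}(0)$.
A \emph{demand} is a partial map $\alpha$ from $V(H)$ to $\{0,1,2,3\}$, and its \emph{classes} are the sets $\alpha^{-1}(i)$ for $i\in\{1,2,3\}$.
A coloring $\chi$ \emph{obeys} $\alpha$ if $\chi(v)\in\{\alpha(v),0\}$ wherever $\alpha$ is defined.
We write $\mu_H(\alpha)$ for the least cost of such a coloring, and call the colorings attaining it \emph{optimal} for $\alpha$.

\begin{lemma}\label{lem:balanced}
Let $\tw(G)\le k$ and let $W\subseteq V(G)$ have at least two vertices.
There is a demand $\alpha\colon W\to\{1,2,3\}$ with $\mu_G(\alpha)\le k+1$ whose classes have size at most $|W|/2$.
There is also a demand $\alpha\colon W\to\{1,2\}$ with $\mu_G(\alpha)\le k+1$ whose classes have size at most $2|W|/3$.
\end{lemma}
\begin{proof}
By~\cite{RS86}, there is a set $X$ of at most $k+1$ vertices such that every component of $G-X$ contains at most half of $W$.
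Partition $W$ into its intersections with these components and the singletons of $W\cap X$.
Merging the two smallest sets until at most three remain gives the first demand.
Continuing until at most two remain gives the second.
\end{proof}

Two graphs containing a vertex set $A$ are \emph{equivalent on $A$} if they have the same value of $\mu$ for every demand whose domain is contained in $A$.

\begin{lemma}\label{lem:glue}
Let $H$ and $H'$ be equivalent on $A$, and let $F$ be a graph that meets each of them exactly in $A$.
Then $F\cup H$ and $F\cup H'$ are equivalent on $V(F)$.
\end{lemma}
\begin{proof}
Given a coloring $\chi$ of $F\cup H$, replace its restriction to $H$ by a coloring of $H'$ that is optimal for $\chi|_A$.
The cost does not increase, and on $V(F)$ colors can only change to zero.
So the result is a coloring of $F\cup H'$ that obeys every demand on $V(F)$ obeyed by $\chi$.
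The other direction is symmetric.
\end{proof}

\begin{proposition}[\cite{KW20,KK26}]\label{pro:cover}
For every graph $H$ and $Y\subseteq V(H)$, there is a set $Z$ of $\OO(|Y|^4)$ vertices that contains, for every partition of $Y$ into at most three sets, a minimum vertex set separating these sets from each other.
Such a set $Z$ can be found in polynomial time.
\end{proposition}

This is Theorem~4 in the arXiv version of~\cite{KW20}, where the algorithm is randomized.
It is derandomized by the work of Koana and Kumabe~\cite{KK26}; see also~\cite[Table~1]{ESW26}.
Theorem~\ref{thm:main} uses only the existence of $Z$.

\begin{lemma}\label{lem:sparsifier}
For every graph $H$ and $A\subseteq V(H)$, there is a graph on $\OO(|A|^4)$ vertices that is equivalent to $H$ on $A$, and it can be found in polynomial time.
\end{lemma}
\begin{proof}
It suffices to preserve $\mu$ for demands $\alpha$ defined on all of $A$, because the value of a partial demand is the minimum over its extensions.
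Attach two pendant vertices to each $a\in A$, and apply Proposition~\ref{pro:cover} to the set $Y$ of pendant vertices.
Given $\alpha$, put both pendant vertices of $a$ into part $\alpha(a)$, or into different parts if $\alpha(a)=0$.
The separating sets that avoid $Y$ are exactly the zero sets of the colorings obeying $\alpha$.
In any separating set, a pendant vertex can be replaced by its neighbor.
Thus $Z'=(Z\setminus Y)\cup A$ contains the zero set of an optimal coloring for every $\alpha$.

Take $H[Z']$ and make $N(C)$ a clique for every component $C$ of $H-Z'$.
The colorings of this graph are exactly the restrictions of the colorings of $H$ with zero set inside $Z'$, so it is as required.
\end{proof}

We call such a graph a \emph{sparsifier} of $H$ on $A$.

\subsection{Bodlaender's compression technique}
We use the recursion of Bodlaender~\cite{Bod96} in the following form; see~\cite[Lemma~2.7]{BDD16} and~\cite[Section~2.3]{Kor21}.

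\begin{proposition}\label{pro:compress}
Let $\omega\ge k$, and consider the task of finding a tree decomposition of width at most $\omega$ or concluding that the treewidth exceeds $k$.
For an $n$-vertex graph, this task reduces in time $\omega^{\OO(1)}n$ to a sequence of instances of the same task, with $\omega^{\OO(1)}n$ vertices in total, each supplied with a tree decomposition of width at most $2\omega+1$.
\end{proposition}

\section{Bounding the number of components}\label{sec:comp}

We first pass to graphs in which deleting few vertices leaves few components.
As in~\cite{Bod96}, we add edges between highly connected vertices, and as in~\cite{LPPS17}, we then separate the graph along cliques.

Call a pair of vertices \emph{forced} if they are joined by $k+2$ internally disjoint paths.
In a decomposition of width at most $k$, a forced pair shares a bag, since otherwise an adhesion avoiding both vertices would separate them.
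Hence making forced pairs adjacent preserves the property $\tw(G)\le k$.

Let $\mathcal C$ be a family of disjoint, pairwise non-adjacent, connected vertex sets.
To \emph{prune} $\mathcal C$, we scan its members in any order.
A pair of vertices is \emph{saturated} once it lies in the neighborhoods of $k+2$ kept members.
We \emph{discard} a member $C$ if all pairs in $N(C)$ are saturated, and \emph{keep} it otherwise.
At the end we make all saturated pairs adjacent.

\begin{lemma}\label{lem:prune}
Pruning adds only forced pairs, and it makes $N(C)$ a clique for every discarded $C$.
If the neighborhoods of the members together contain $y$ vertices, then at most $(k+2)y^2$ members are kept.
\end{lemma}
\begin{proof}
A saturated pair is joined by a path through each of $k+2$ members.
Every kept member raises the count of some unsaturated pair.
\end{proof}

\begin{lemma}\label{lem:parts}
Let $w\ge k$.
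Given $G$ with an elimination ordering $\sigma$ of width less than $w$, one can in time $w^{\OO(1)}n$ add forced pairs to obtain a graph $G^+$ in which $\sigma$ has the same width, and find a partition $(P_1,\dots,P_z)$ of $V(G)$ and cliques $K_1,\dots,K_z$ of $G^+$ of size less than $w$.
With $G_j=G^+[P_j\cup K_j]$, they satisfy the following.
\begin{enumerate}
\item $K_j$ is contained in $P_{j+1}\cup\dots\cup P_z$ and contains every neighbor of $P_j$ in this union.
\item A vertex that precedes all its neighbors gets no new edges and lies in no $K_j$. If it is in $P_j$, then all its neighbors are in $G_j$.
\item For every vertex set $S$, the graph $G_j-S$ has $\OO(w^3(|S|+1))$ components.
\end{enumerate}
\end{lemma}
\begin{proof}
For every vertex $v$, prune the family of the sets $D_u$ of its children.
Their neighborhoods lie in $N(D_v)\cup\{v\}$, so $\OO(w^3)$ children are kept.
The new edges lie inside sets $N(D_u)$ and would be created by the elimination anyway.
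Thus the width, the forest, and the sets $D_v$ and $N(D_v)$ are unchanged.

Cut the forest above every discarded child.
Let $P_1,\dots,P_z$ be the resulting trees, ordered by their top vertices, and let $K_j=N(D_u)$ for the top vertex $u$ of $P_j$.
This is a clique, possibly empty, and the first property holds.
Induction from the top shows that $N(D_v)\subseteq P_j\cup K_j$ for all $v\in P_j$.
As every vertex of a set $N(D_v)$ has an earlier neighbor, the second property follows.

Let $v\in P_j$.
The set $D_v\setminus P_j$ is a union of discarded sets, and a shortest path with ends outside a discarded set never enters it, as its neighborhood is a clique.
So $D_v\cap P_j$ is connected in $G^+$, and it is adjacent to the parent of $v$ if there is one.

Now fix $S$, and let $Y$ be the union of $K_j$ and the sets $N(D_s)$ for $s\in S\cap P_j$.
At most $w(|S|+1)$ components of $G_j-S$ meet $Y$.
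Let $C$ be any other component and $v$ its last vertex, so that $C\subseteq D_v\cap P_j$.
If this inclusion were strict, then $C$ would have a neighbor $s\in S\cap D_v\cap P_j$.
The connected set $C$ would meet $N[D_s]$ and contain $v\notin D_s$, so it would meet $N(D_s)\subseteq Y$, a contradiction.
Hence $C=D_v\cap P_j$.
It follows that $v$ is either the top of $P_j$ or a kept child of a vertex of $S$, which leaves $\OO(w^3|S|)+1$ possibilities.
\end{proof}

The graphs $G_j$ have at most $wn$ vertices in total, and they can be treated independently.
Indeed, take for each $G_j$ an ordering of width at most $\omega$ that ends with $K_j$, omit $K_j$, and concatenate these lists.
Eliminating $P_j$ leaves no new edge behind, so the result is an ordering of $G^+$, and hence of $G$, of width at most $\omega$.

\section{Improving a partial decomposition}\label{sec:improve}

In this section and the next, $\omega$ is the width we aim for.
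We allow parts of the graph to be left undecomposed, provided that they can be completed later.

\begin{definition}
A \emph{partial decomposition} of $G$ is a tree decomposition with a designated subtree of \emph{core nodes}, of the following form.
Let $U$ be the union of the core bags, and call the components of $G-U$ \emph{pockets}.
Then the remaining nodes are leaves attached to the core, one with bag $N[C]$ for each pocket $C$.
A pocket $C$ is \emph{good} if $G[N[C]]$ has a tree decomposition of width at most $\omega$ in which $N(C)$ is a bag.
\end{definition}

Edges inside $N(C)$ do not affect whether $C$ is good.
A partial decomposition is \emph{reduced} if its core is.
Suppose that all pockets are good and all core bags have size at most $\omega+1$.
Eliminating first the pockets and then $U$ gives an ordering of width at most $\omega$, which can be made to end with any given clique in $U$.

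\subsection{Choosing the coloring}\label{sec:choose}
A demand $\alpha\colon W\to\{1,2,3\}$ is \emph{splitting} if $\mu_G(\alpha)+|\alpha^{-1}(i)|<|W|$ for all $i\in\{1,2,3\}$.
Let $T$ be a reduced partial decomposition rooted at a core node $r$, and let $\alpha_r$ be a splitting demand with domain $W\subseteq B_r$.
For a demand $\alpha_t$ on a subset of $B_t$, call a coloring of $G[V_t]$ \emph{maximal} if it is optimal and, among the optimal colorings, its zero set has an inclusion-maximal intersection with $B_t$.

We construct a coloring $\chi$ of $G$ from the top down.
Declare $r$ \emph{active}, and start with a maximal coloring for $\alpha_r$.
Then visit every child $t$ of an active node, and let $\alpha_t=\chi|_{A_t}$.
\begin{itemize}
\item If $\alpha_t$ takes two different non-zero values, then $t$ is \emph{active}. Replace $\chi$ on $V_t$ by a maximal coloring for $\alpha_t$.
\item Otherwise $t$ is a \emph{border node}. Its \emph{color} is the non-zero value of $\alpha_t$, or $1$ if there is none. Give this color to all of $V_t\setminus A_t$.
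\end{itemize}
This rule replaces the tie-breaking by depth in~\cite{Kor21}, which sparsifiers do not support.

\begin{lemma}\label{lem:consistent}
The visit to $t$ changes neither $\chi|_{A_t}$ nor the cost of $\chi$.
In the end, $\chi|_{V_t}$ is maximal for $\alpha_t$ at every active node $t$.
\end{lemma}
\begin{proof}
Let $s$ be the parent of $t$.
By induction, $\chi|_{V_s}$ is maximal for $\alpha_s$ before the visit.
In both cases the new coloring of $G[V_t]$ is optimal for $\alpha_t$.
So it costs no more than the old one, and on $A_t=V_t\cap B_s$ it differs from it only by additional zeros.
The result on $V_s$ is therefore a coloring that obeys $\alpha_s$, has no larger cost, and keeps all zeros in $B_s$.
By maximality, its cost and its zeros in $B_s$ are unchanged.
All previously visited bags meet $V_t$ inside $A_t$, so the earlier choices remain maximal.
\end{proof}

Let $X$ be the zero set of the final coloring, and let $C_i=\chi^{-1}(i)$.
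For every node $t$ and $i\in\{1,2,3\}$, put
\[
B_t^i=(B_t\cap C_i)\cup(X\cap V_t),\qquad A_t^i=(A_t\cap C_i)\cup(X\cap V_t).
\]

\begin{lemma}\label{lem:shrink}
Let $i\in\{1,2,3\}$.
\begin{enumerate}
\item Suppose that $S\subseteq Y\subseteq V(G)$, and that $Y\setminus S$ avoids $W$ and has no neighbor outside $Y$. Then $|S\cap C_i|+|X\cap Y|\le|S|$. In particular, $|A_t^i|\le|A_t|$ for all $t\neq r$.
\item Every active node $t$ satisfies $|B_t^i|<|B_t|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, recolor $S\setminus C_i$ with $0$ and the rest of $Y$ with $i$.
This gives a coloring of $G$ that obeys $\alpha_r$, so optimality implies $|X\cap Y|\le|S\setminus C_i|$.

For the second claim, the root satisfies $|B_r^i|\le|B_r\setminus W|+|\alpha_r^{-1}(i)|+|X|<|B_r|$.
For an active node $t\ne r$, color $B_t\setminus C_i$ with $0$ and the rest of $V_t$ with $i$.
This coloring of $G[V_t]$ obeys $\alpha_t$.
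Since $A_t$ contains a non-zero color other than $i$, its zero set strictly contains $X\cap B_t$.
By maximality it is not optimal, which means that $|B_t\setminus C_i|>|X\cap V_t|$.
\end{proof}

\subsection{The improvement operation}
We now rebuild $T$ around the root.
\begin{enumerate}
\item Replace the subtree of active core nodes by three copies, giving the $i$th copy of $t$ the bag $B_t^i$. Join the three copies of $r$ to a new core node with bag $X$.
\item Attach each border node of color $i$, with its subtree, to the $i$th copy of its parent.
\item Replace each active pocket $C$ by the components of $G[C\setminus X]$. Attach those of color $i$ to the $i$th copy of its parent.
\item Reduce the subtree formed by the new core nodes and the border core nodes. We call the result the \emph{rebuilt subtree}.
\end{enumerate}

\begin{lemma}\label{lem:valid}
The result is a reduced partial decomposition of $G$ whose core bags have union $U\cup X$.
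The bags of the border nodes survive the reduction.
If all pockets were good, then all pockets are still good.
\end{lemma}
\begin{proof}
The bags $B_t^i$, over all nodes $t$ of $T$, form a tree decomposition of $G[C_i\cup X]$ whose root contains $X$.
Joining these three decompositions at a bag $X$ gives one of $G$.
A border node $t$ of color $i$ satisfies $V_t\subseteq C_i\cup X$ and $X\cap V_t\subseteq A_t$.
So its subtree is unchanged in the $i$th copy, while in the other copies its bags are contained in the bag of its parent and can be dropped.
A new pocket $C'\subseteq C_i$ arising from an active leaf $t$ has $N(C')\subseteq A_t^i$, so these pockets can replace the leaf bag $B_t^i$.
Thus the first three steps give a partial decomposition as claimed.

Every border core node $t$ has a vertex in $B_t\setminus A_t$, and this vertex occurs in no bag outside the subtree of $t$.
So $B_t$ survives the last step, and the whole core is then reduced.

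Finally, let $C'\subseteq C_i$ arise from a good pocket $C$.
Take a decomposition witnessing that $C$ is good, rooted at $N(C)$.
Replace each bag $S$ by $(S\cap C_i)\cup(X\cap Y)$, where $Y$ is the union of the bags in its subtree.
As $Y\setminus S\subseteq C$, the first part of Lemma~\ref{lem:shrink} shows that no bag grows.
We obtain a decomposition of $G[N[C]\cap(C_i\cup X)]$ whose root contains $N(C')$, and restricting it to $N[C']$ shows that $C'$ is good.
\end{proof}

\subsection{Amortization}
We use two potentials, one for the work done by the operations and one for their number.
Let $\Phi(T)$ be the number of ordered pairs of vertices, not necessarily distinct, that share a core bag.
Counting each pair at its topmost node gives, for any choice of the root,
\[
\Phi(T)=\sum_{t\text{ core}}\bigl(|B_t|^2-|A_t|^2\bigr).
\]

\begin{lemma}\label{lem:pairs}
Suppose that the core bags have size at most $w$.
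An operation with $a$ active core nodes changes $\Phi$ by at most $3w^2-a$.
\end{lemma}
\begin{proof}
Reducing does not change $\Phi$, so consider the first three steps.
The terms of inactive core nodes stay the same.
The term of $r$ is positive, and the bag $X$ and the copies of $r$ together contribute at most $3w^2$.
For an active core node $t\ne r$, the $i$th copy has adhesion $A_t^i$, and $|B_t^i|-|A_t^i|=|(B_t\setminus A_t)\cap C_i|$.
By Lemma~\ref{lem:shrink},
\[
\sum_{i=1}^3\bigl(|B_t^i|^2-|A_t^i|^2\bigr)\le|B_t\setminus A_t|\cdot\bigl(|B_t|+|A_t|-1\bigr)\le|B_t|^2-|A_t|^2-1,
\]
where the last inequality holds because $T$ is reduced.
\end{proof}

The \emph{excess} of a bag $B$ is $\max\{0,|B|-\omega-1\}$, and $\Psi(T)$ is the total excess of the core bags.

\begin{lemma}\label{lem:excess}
An operation with $|X|\le(\omega+1)/2$ does not increase $\Psi$.
\end{lemma}
\begin{proof}
The bag $X$ has no excess, and reducing only removes bags.
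For an active core node $t$, let $I$ be the set of those $i$ for which $B_t^i$ has positive excess.
If $|I|\le1$, then by Lemma~\ref{lem:shrink} the copies have no more excess than $B_t$.
If $|I|\ge2$, then
\[
\sum_{i\in I}\bigl(|B_t^i|-\omega-1\bigr)\le|B_t|+|I|\bigl(|X|-\omega-1\bigr)\le|B_t|-\omega-1.\qedhere
\]
\end{proof}

\section{Implementation with polynomial overhead}\label{sec:impl}

\subsection{Overview}
Let $k\le\omega<w$.
A \emph{finder} is a routine that receives a graph $L$ and a set $W$ of $\omega+2$ of its vertices.
It either fails or returns a demand on a subset of $W$ that is splitting in $L$.
It must not fail if $L$ is equivalent on $W$ to a graph of treewidth at most $k$.
A \emph{local step} is one of the following:
\begin{itemize}
\item a call to the finder on a graph with $w^{\OO(1)}$ vertices;
\item computing a sparsifier or a maximal coloring of a graph with $w^{\OO(1)}$ vertices;
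\item computing a sparsifier or a maximal coloring of $G[N[C]]$ for a pocket $C$. Of the coloring we only need its zero set $X'$, the graph $G[N(C)\cup X']$, and a name and the neighborhood of each component of $G[C\setminus X']$.
\end{itemize}
Pockets are accessed only through local steps.

\begin{lemma}\label{lem:engine}
Suppose that $G-S$ has at most $\Delta=w^{\OO(1)}$ components whenever $|S|\le w$.
We are given a finder and a partial decomposition of $G$ with $\nu$ nodes and good pockets.
Its core bags have size at most $w$ and come with the subgraphs they induce.

Then we can conclude that $\tw(G)>k$, or compute a partial decomposition with good pockets whose core bags have size at most $\omega+1$ and cover the original core bags.
The number of local steps and the remaining running time are at most $w^{\OO(1)}(\nu+n)$.
They are at most $w^{\OO(1)}\nu$ if every demand $\alpha$ returned by the finder has $\mu(\alpha)\le(\omega+1)/2$.
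\end{lemma}

We prove the lemma in the next two subsections.

\subsection{The data structure}
We keep the decomposition reduced and rooted at a core node.
Every branch of the tree at a core node $t$ then contains a component of $G-B_t$, so $t$ has degree at most $\Delta$.

As in the flow algorithms of Hagerup et al.~\cite{HKNR98}, we represent subtrees by small equivalent graphs.
Every core node $t$ stores $G[B_t]$, and every node $t$ other than the root stores a sparsifier $H_t$ of $G[V_t]$ on $A_t$.
For a core node $t$, let $L_t$ be the union of $G[B_t]$ and the graphs $H_u$ of its children, taken to be disjoint outside $B_t$.
It has $w^{\OO(1)}$ vertices, and by Lemma~\ref{lem:glue} it is equivalent to $G[V_t]$ on $B_t$.
So $H_t$ is obtained from $L_t$ by one local step, and all sparsifiers can be initialized bottom-up.
Moving the root to an adjacent core node requires only one new sparsifier, that of the old root.

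Next consider an improvement operation with $a$ active core nodes.
At an active core node $t$, we compute a maximal coloring of $L_t$ for $\alpha_t$ and keep its restriction $\beta$ to $B_t$.
By equivalence, some coloring of $G[V_t]$ that is optimal for $\alpha_t$ obeys $\beta$.
No optimal coloring of $G[V_t]$ has a zero set in $B_t$ strictly containing that of $\beta$, since by equivalence $L_t$ would then have one too.
Hence $\beta$ extends to a maximal coloring of $G[V_t]$, as required in Section~\ref{sec:choose}.
An active pocket takes one local step, and nothing is computed below the border nodes.

The sets $X\cap V_t$ and the graphs $G[B_t^i]$ are then assembled bottom-up.
For the latter, note that an edge inside $B_t^i$ lies either inside $B_t$ or inside $A_u^i$ for an active child $u$.
There are at most $a\Delta$ border nodes, and at most $\Delta$ new pockets at each new node.
Finally, we root the rebuilt subtree anywhere, and compute the sparsifiers of the new pockets and of its nodes.
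All other sparsifiers remain valid.
The operation thus takes $w^{\OO(1)}a$ local steps and time.

\subsection{The algorithm}
We run phases $p=w,w-1,\dots,\omega+2$.
Phase $p$ starts with all core bags of size at most $p$, and removes those of size $p$ by a depth-first search similar to that of~\cite{Kor21}.
A core node is \emph{fresh}, on the stack, or \emph{closed}.
Initially the root is on the stack and all other core nodes are fresh.
As long as the stack is non-empty, we move the root to its top node $r$ and apply the first possible rule.
\begin{enumerate}
\item If $|B_r|=p$, call the finder on $L_r$ and any $\omega+2$ vertices of $B_r$. If it fails, conclude that $\tw(G)>k$. Otherwise perform the improvement operation, remove the active and border nodes from the stack, and make the whole rebuilt subtree fresh. If the stack is now empty, push a node of the rebuilt subtree.
\item If $r$ has a fresh neighbor, push it.
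\item Pop $r$ and close it.
\end{enumerate}

We claim that the stack is always a path in the tree, and that the core nodes that are not closed form a subtree.
The second rule clearly preserves this, and the third removes a leaf of that subtree.
In the first rule, the active and border nodes form a subtree containing $r$, so they meet the stack in a top segment.
The rebuilt subtree takes the place of the core nodes among them, is fresh, and is adjacent to all their remaining core neighbors.
This proves the claim.
When the last node of the stack is closed, it has only closed core neighbors, so all core nodes are closed.
All core bags then have size less than $p$.

Let $q$ be the total number of operations.
By Lemma~\ref{lem:shrink}, an operation in phase $p$ removes a core bag of size $p$ and creates none.
A reduced core has at most $n$ nodes, so $q\le wn$.
If the finder always guarantees $\mu(\alpha)\le(\omega+1)/2$, then Lemma~\ref{lem:excess} gives $\Psi\le w\nu$ throughout.
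Every phase then starts with at most $w\nu$ core bags of size $p$, so $q\le w^2\nu$.

Initially $\Phi\le w^2\nu$, so by Lemma~\ref{lem:pairs} the operations have at most $w^2(\nu+3q)$ active core nodes in total.
Up to a factor $w^{\OO(1)}$, this bounds their cost and the number of times that a node becomes fresh.
It therefore also bounds the pushes and pops, and the moves of the root through rebuilt subtrees.
Together with Lemma~\ref{lem:valid}, this proves Lemma~\ref{lem:engine}.\qed

\subsection{Consequences}
\begin{corollary}\label{cor:steps}
Given a finder for $\omega\ge k$, one can compute a tree decomposition of $G$ of width at most $\omega$, or conclude that $\tw(G)>k$, with $\omega^{\OO(1)}n$ local steps and $\omega^{\OO(1)}n$ further time.
All local steps concern graphs on $\omega^{\OO(1)}$ vertices.
\end{corollary}
\begin{proof}
By Proposition~\ref{pro:compress}, we may assume that an ordering of width less than $w=2\omega+2$ is given.
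Apply Lemma~\ref{lem:parts}.
Then apply Lemma~\ref{lem:engine} to each $G_j$, using the decomposition given by the ordering and no pockets, and combine the results as in Section~\ref{sec:comp}.
\end{proof}

For $\omega=2k+1$, the \emph{exhaustive finder} tries all demands $\alpha\colon W\to\{1,2,3\}$ with classes of size at most $k+1$, and returns one with $\mu_L(\alpha)\le k+1$.
Such a demand is splitting because $|W|=2k+3$, and by Lemma~\ref{lem:balanced} this is a finder.
The input of a local step in Corollary~\ref{cor:steps} has $k^{\OO(1)}$ bits.
So we can answer all possible local steps in advance by brute force, which gives the following.

\begin{corollary}\label{cor:additive}
In time $k^{\OO(1)}n+2^{k^{\OO(1)}}$, one can compute a tree decomposition of $G$ of width at most $2k+1$ or conclude that $\tw(G)>k$.
\end{corollary}

\section{Implementation in truly linear time}\label{sec:linear}

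\subsection{Tables}
In this section $\omega=2k+1$.
We use a constant number of tables.
Each has keys of at most $k^c$ bits, for an absolute constant $c$, and can be filled by brute force in time $2^{k^{\OO(1)}}$.
If $k^c>\log n$, then Corollary~\ref{cor:additive} already takes time $2^{k^{\OO(1)}}$.
So we assume that a key fits into one word.
A lookup then takes constant time, plus the time to read the answer.
A graph on $k^{\OO(1)}$ numbered vertices is encoded by its adjacency matrix, in constant time per edge.

We \emph{peel} a vertex set $C$ whose neighborhood is a clique as follows.
We find an order in which $C$ can be eliminated with all degrees at most $k$, append it to the output, and delete $C$.
Such an order exists if the current graph has treewidth at most $k$, and it depends only on the edges incident with $C$.
Eliminating $C$ leaves no new edge behind, so it remains to order the rest of the graph.

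\subsection{Contracting the graph}
The next lemma replaces the partitioning step of~\cite{KLS26}.
That step groups small components by their neighborhoods, of which there can be exponentially many per vertex.
We prune these components instead.

\begin{lemma}\label{lem:contract}
Let $h=k^{\OO(1)}$ be a positive integer.
Given the tables, in time $\OO(n+m)$ one can conclude that $\tw(G)>k$, or obtain a graph $G'$ from $G$ by pruning and peeling, together with a partition of $V(G')$ into at most $4n/h$ connected parts of size $k^{\OO(1)}$.
\end{lemma}
\begin{proof}
Put $\lambda=k^2h$ and $d=2k(k+2)h\lambda^2$.
Let $F$ be the set of vertices of degree at least $d$, so that $|F|\cdot(k+2)\lambda^2\le n/h$.
Each vertex of $F$ is a part of its own.
A component of $G-F$ with at least $h$ vertices has maximum degree less than $d$, so a spanning tree splits it in linear time into connected parts of size between $h$ and $hd$ (see~\cite{KLS26}).
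This gives at most $n/h$ parts.
Call the other components \emph{small}, and peel those without neighbors.

Let $f(v)$ be the number of small components adjacent to $v\in F$, and sort $F$ as $v_1,v_2,\dots$ by non-increasing $f$.
The \emph{owner} of a small component is its last neighbor in this order.
Let $Y_v$ be the union of the neighborhoods of the components owned by $v$, and call $v$ \emph{crowded} if $|Y_v|>\lambda$.
All of this is computed in time $\OO(n+m)$.

We claim that if $\tw(G)\le k$, then the crowded vertices own at most $n/h$ components.
Contract every small component into its owner.
In the resulting minor, a crowded vertex has at least $\lambda$ earlier neighbors in $F$, while $v_1,\dots,v_i$ span at most $ki$ edges.
So the $j$th crowded vertex has index at least $j\lambda/k=jkh$.
Its value of $f$ is therefore at most the average of $f$ over the $j$th block of $kh$ consecutive indices.
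Summing over $j$ gives at most $\sum_v f(v)/(kh)\le m/(kh)\le n/h$, as claimed.
If the bound fails we stop, and otherwise these components become parts.

For every other $v\in F$, prune the family of components that it owns.
To do this quickly, number the vertices of $Y_v$, and keep the counts of all its pairs, capped at $k+2$, in one word.
A component $C$ is processed by forming the bit mask of $N(C)$ and making one lookup, which returns the decision and the new counts.
Adding the saturated pairs takes $\OO(\lambda^2)$ time per owner and $\OO(n)$ in total.
Each discarded component $C$ has $|N[C]|\le h+\lambda$, and is peeled by one lookup in time linear in its vertices and incident edges.
By Lemma~\ref{lem:prune}, at most $|F|(k+2)\lambda^2\le n/h$ components are kept, and they become parts.
\end{proof}

\subsection{Finding good pockets}
The following marking argument is familiar from protrusion decompositions~\cite{FLMS12}.
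What matters here is that it loses exactly a factor of two in the bag size.

\begin{lemma}\label{lem:pockets}
Let $\tw(Q)\le k$ and $Y\subseteq V(Q)$.
There is a set $M\supseteq Y$ of at most $2(k+1)|Y|$ vertices such that every component of $Q-M$ is good for $\omega=2k+1$.
\end{lemma}
\begin{proof}
Take a rooted decomposition of $Q$ of width at most $k$.
For each vertex of $Y$ mark a node containing it, and close the marked set under lowest common ancestors.
At most $2|Y|$ nodes are marked, and each component of the unmarked nodes has at most two marked neighbors.
Let $M$ be the union of the marked bags.

A component $C$ of $Q-M$ occurs in only one such component $T'$.
Let $B$ and $B'$ be the bags of the marked neighbors of $T'$, where a missing neighbor is treated as an empty leaf.
Then $N(C)\subseteq B\cup B'$.
Take $T'$ together with the node of $B'$, and add $B$ to every bag.
All bags have size at most $2k+2$, and one of them contains $N(C)$.
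Restricting to $N[C]$ shows that $C$ is good.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Every graph below arises from $G$ by adding forced pairs and taking minors.
If one of them turns out to have treewidth more than $k$, we conclude that $\tw(G)>k$.

\paragraph{Cutting into pieces}
Apply Lemma~\ref{lem:contract}, contract the parts of $G'$, and remove parallel edges by radix sort.
Run Corollary~\ref{cor:additive} on the contracted graph, and convert the result to a decomposition of maximum degree three with $\OO(n/h)$ nodes.
For a sufficiently large polynomial $h$, this takes time $\OO(n+m)+2^{k^{\OO(1)}}$.
Each bag stands for at most $b=k^{\OO(1)}$ vertices of $G'$.
Put $w=6(k+1)b$.

Let $\ell=w^{\OO(1)}$ be a parameter to be chosen at the end.
Partition the tree in linear time into $\pi=\OO(1+n/\ell)$ subtrees, each with at most $\ell$ nodes and at most three edges leaving it~\cite{Fre97}.
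Each subtree defines a \emph{piece} $Q$ on the at most $\ell b$ vertices represented in its bags.
The \emph{boundary} $\partial Q$ consists of the at most $3b$ vertices represented in the adhesions of the leaving edges.
The other vertices of $Q$ are \emph{interior}, and the edges of $Q$ are the edges of $G'$ with an interior end.
An interior vertex belongs to one piece only, and this piece contains all its neighbors.
So all pieces can be numbered and encoded in time $\OO(n+m+b\pi)$.

\paragraph{Processing a piece}
The following computation depends only on the code of $(Q,\partial Q)$, so it takes one lookup.
While there is a set $S$ of at most $w$ vertices such that more than $(k+2)w^2$ components of $Q-S$ avoid $\partial Q$, prune these components and peel the discarded ones.
They consist of interior vertices, so these are valid steps in the whole graph.
By Lemma~\ref{lem:prune}, each round deletes a vertex.
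The final piece $Q$ has the following property:
\begin{equation}\label{eq:few}
\text{if $|S|\le w$, then at most $(k+2)w^2$ components of $Q-S$ avoid $\partial Q$.}
\end{equation}
Apply Lemma~\ref{lem:pockets} to it with $Y=\partial Q$, obtaining a set $M_Q$ of at most $w$ vertices.
The lookup returns the peeled vertices in order, the code of the final piece, the graph $Q[M_Q]$, and a bit mask and the neighborhood of each component of $Q-M_Q$.
By~\eqref{eq:few}, the answer has $w^{\OO(1)}$ words apart from the peeled vertices.
Here and below, the exponent in $w^{\OO(1)}$ is independent of the choice of $\ell$.

Let $G''$ be the graph that remains when all pieces have been processed; we never write it out.
The sets $M_Q$, arranged like the pieces, form the core of a partial decomposition of $G''$.
Its pockets are the components of the graphs $Q-M_Q$, and they are good.

\paragraph{Bounding the components}
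Let $G^\circ$ be obtained from $G''$ by contracting every pocket to a vertex.
It has $w^{\OO(1)}\pi$ vertices and can be built explicitly in time $\OO(n+m)+w^{\OO(1)}\pi$.
Eliminating the contracted vertices first, and the others according to the core, gives an ordering of width less than $w$.
Apply Lemma~\ref{lem:parts} to $G^\circ$ and this ordering, obtaining graphs $G_j^\circ$ and cliques $K_j$.
By its second property, the new edges and the cliques avoid the contracted vertices.
The new edges are also forced pairs of $G''$, because pockets are connected.
Let $G_j''$ be $G_j^\circ$ with its pockets expanded again.
Take the decomposition of $G_j^\circ$ given by the ordering, and delete the contracted vertices from its bags.
This is the core of a partial decomposition of $G_j''$ with good pockets and $\OO(|V(G_j^\circ)|)$ nodes.

We check that $G_j''-S$ has $w^{\OO(1)}$ components whenever $|S|\le w$.
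Let $S^\circ\subseteq V(G_j^\circ)$ consist of the vertices of $S$ outside the pockets, the contracted vertices whose pockets meet $S$, and the neighbors of these contracted vertices.
Then $|S^\circ|\le w^2$.
A component of $G_j''-S$ either contains an uncontracted vertex of $S^\circ$, or lies inside a pocket that meets $S$, or is the expansion of a component of $G_j^\circ-S^\circ$.
There are at most $w^2$ components of the first kind.
By~\eqref{eq:few} there are at most $(k+2)w^3$ of the second, and by Lemma~\ref{lem:parts} there are $\OO(w^5)$ of the third.

\paragraph{Improving the core}
Apply Lemma~\ref{lem:engine} to each $G_j''$ with the exhaustive finder.
Its demands satisfy $\mu(\alpha)\le k+1=(\omega+1)/2$, so the second bound of the lemma applies.
All these calls together use $w^{\OO(1)}\pi$ local steps and time.

Every pocket $C$ that arises is a subset of an original pocket, so we name it by its piece and a bit mask.
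All edges incident with $C$ are in the code of that piece, and the edges inside $N(C)$ are stored at its parent.
Hence a key describing $G_j''[N[C]]$ and a demand on $N(C)$ can be formed in time $w^{\OO(1)}$.
The answer has $w^{\OO(1)}$ words.
Thus every local step is a lookup that takes time $w^{\OO(1)}$, however large the pieces are.

In the end there are $w^{\OO(1)}\pi$ pockets.
For each pocket $C$, one more lookup gives, in time $\OO(|C|)+w^{\OO(1)}$, an order in which it can be eliminated with degrees at most $2k+1$.
Appending the core vertices gives an ordering of $G_j''$ of width at most $2k+1$ that ends with $K_j$.
We concatenate these orderings as in Section~\ref{sec:comp} and place them after the peeled vertices.

The total time is $\OO(n+m)+w^{\OO(1)}(1+n/\ell)+2^{k^{\OO(1)}}$.
Choosing $\ell$ to be a sufficiently large power of $w$ proves the theorem.\qed

\section{Reducing the exponential factor}\label{sec:base}

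We now use Corollary~\ref{cor:steps} without tables.
Sparsifiers take polynomial time by Lemma~\ref{lem:sparsifier}.
A maximal coloring reduces to optimal colorings: for each $v\in B_t$ in turn, demand color $0$ at $v$ if this does not increase $\mu$.
An optimal coloring is a minimum vertex multiway cut, once we delete the vertices with demand $0$ and attach a terminal to each class.
It can be found in time $2^{\mu}$ times a polynomial~\cite{CPPW13}, and $\mu\le|X|\le\omega+1$ in all our calls.
If the finder uses only two classes, then the third color is never needed, and maximum flow suffices.
It remains to give faster finders.

For vertex weights $x\ge0$, the weight of a path includes both of its ends.
For a vertex or vertex set $Y$, let $d_Y(v)$ be the least weight of a path from $Y$ to $v$, not counting $x_v$.

\subsection{Proof of Theorem~\ref{thm:nine}}
Let $\omega=2k+1$, so that colorings take time $4^kk^{\OO(1)}$.
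The finder tries all of the at most $3^{2k+3}$ partitions $(W_1,W_2,W_3)$ of $W$ with $k+1\ge|W_1|\ge|W_2|\ge|W_3|$.
For each, it solves the linear relaxation of multiway cut~\cite{GVY04}: it looks for weights $x\ge0$ on $V(L)$, of total at most $k+1$, under which every path between different classes has weight at least $1$.
By Lemma~\ref{lem:balanced}, it may fail if no partition has such weights.
Otherwise we round them as follows.

For $\theta\in[0,1/2)$, the set
\[
S_i(\theta)=\{v: d_{W_i}(v)\le\theta<d_{W_i}(v)+x_v\}
\]
separates $W_i$ from the other two classes.
Fix $v$, write $d_i=d_{W_i}(v)$, and let $I_i$ be the interval of those $\theta$ with $v\in S_i(\theta)$.
Its length $|I_i|$ is at most $x_v$.
For $i\ne j$ we have $d_i+x_v+d_j\ge1$.
So if $I_i$ and $I_j$ are both non-empty, then they equal $[d_i,1/2)$ and $[d_j,1/2)$.
In that case they are nested, and their lengths add up to $1-d_i-d_j\le x_v$.
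In all cases, $|I_1|+|I_2\cup I_3|\le x_v$.

Averaging shows that some $\theta$ satisfies $|S_1(\theta)|+|S_2(\theta)\cup S_3(\theta)|\le2k+2<|W|$, and we find one by trying the endpoints of the intervals.
If $|S_2(\theta)\cup S_3(\theta)|<|W|-|W_1|$, then the demand with classes $W_1,W_2,W_3$ is splitting.
Otherwise $|S_1(\theta)|<|W_1|\le|W_2\cup W_3|$, and the demand with classes $W_1$ and $W_2\cup W_3$ is splitting.
The finder takes time $9^kk^{\OO(1)}$, and Corollary~\ref{cor:steps} proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:tradeoff}}
This finder conditions on the centers of heavy balls, an idea of Manurangsi and Trevisan~\cite{MT18}.
For light balls it uses the random partition of C\u{a}linescu, Karloff, and Rabani~\cite{CKR04}, as applied to vertex separators by Lee~\cite{Lee19}.

Let $g\ge2$ be an integer depending on $\varepsilon$.
We may assume $k\ge g$, as otherwise Theorem~\ref{thm:nine} suffices.
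Put $p=|W|=\omega+2=\lceil ck\log g\rceil$ for a large absolute constant $c$, and call the vertices of $W$ \emph{terminals}.
A demand with two classes is splitting exactly when $\mu$ is smaller than both class sizes.

Let $\mathcal P$ be the polytope of pairs $(x,\rho)$, where $x\in[0,1]^{V(L)}$ has total weight at most $k+1$ and $\rho$ is a pseudometric on $W$ with values in $[0,1]$, subject to two conditions:
\begin{itemize}
\item every path between terminals $u$ and $v$ has weight at least $\rho(u,v)$;
\item $\sum_{v\in W}\rho(u,v)\ge p/3$ for every $u\in W$.
\end{itemize}
With distance variables, $\mathcal P$ has a description of polynomial size.
For $R\subseteq W$ and $\tau\colon R\to\{1,2\}$, let $\mathcal P_\tau\subseteq\mathcal P$ be the face on which, for all $u,v\in R$, the distance $\rho(u,v)$ is $0$ if $\tau(u)=\tau(v)$ and $1$ otherwise.

We look for a point $(x,\rho)$ that, for every $R$ with $|R|\le p/g$, is a convex combination of points from the faces $\mathcal P_\tau$ with $\tau\colon R\to\{1,2\}$.
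Using one scaled copy of the variables for each $\tau$, this is a linear program of size $2^{\OO(k\log^2g/g)}k^{\OO(1)}$.
For a suitable $g=(1/\varepsilon)^{\OO(1)}$, it is solved in time $2^{\varepsilon k}k^{\OO(1)}$.
The second demand of Lemma~\ref{lem:balanced} gives an integral solution, so the finder may fail if the program is infeasible.
Otherwise put $\delta=1/100$, and call a terminal \emph{light} if fewer than $g$ terminals are within $\rho$-distance $\delta$ of it.

\paragraph{At most $\delta p$ terminals are light}
Let $R$ be a maximal set of non-light terminals with pairwise distances greater than $2\delta$.
Their balls of radius $\delta$ are disjoint, so $|R|\le p/g$.
For $u\in W$, let $\bar u$ be a nearest member of $R$.
Then $\sum_u\rho(u,\bar u)\le3\delta p$, and so some point $(x',\rho')\in\mathcal P_\tau$ of the convex combination for $R$ satisfies the same bound.

Color each terminal $u$ with $\tau(\bar u)$.
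For any $v\in R$, the inequality $\sum_u\rho'(v,u)\ge p/3$ and the triangle inequality show that at least $(1/3-3\delta)p$ terminals differ in color from $v$.
So both colors occur in $R$, and each has at least this many terminals.
Omit the at most $12\delta p$ terminals with $\rho'(u,\bar u)>1/4$.
Two classes of size more than $p/6$ remain, and every path between them has $x'$-weight at least $1/2$.
By Menger's theorem, $\mu\le2k+2<p/6$, so this demand is splitting.

\paragraph{More than $\delta p$ terminals are light}
Choose $\theta\in[0,\delta/3)$ and an order of the light terminals uniformly at random.
For a vertex $v$, consider the first light terminal $u$ with $d_u(v)\le\theta$, if there is one.
Put $v$ into $X$ if $\theta<d_u(v)+x_v$, and into the \emph{cluster} of $u$ otherwise.
Every neighbor $v'$ of a vertex in the cluster of $u$ has $d_u(v')\le\theta$.
Applying this to both ends of an edge shows that no edge of $L-X$ leaves a cluster.
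Every light terminal lies in $X$ or in a cluster, and every cluster contains fewer than $g$ terminals.

Suppose that $x_v\le\delta/3$.
The light terminals $u$ with $d_u(v)<\delta/3$ are pairwise within distance $\delta$, so there are fewer than $g$ of them.
The $j$th nearest of them puts $v$ into $X$ only if $\theta$ lies in an interval of length $x_v$ and it precedes the $j-1$ nearer ones.
Hence $\Pr[v\in X]\le\sum_{j<g}3x_v/(\delta j)=\OO(x_v\log g)$, and this bound is trivial when $x_v>\delta/3$.
The expected size of $X$ is thus $\OO(k\log g)$.
We find such a set deterministically by conditional expectations: there are polynomially many relevant values of $\theta$, and given $\theta$ and a prefix of the order, each probability is a ratio of two counts.

Distribute the light terminals greedily into two classes, keeping each cluster together.
Both classes have size at least $(\delta p-g)/2$, which exceeds $|X|$ when $c$ is large.
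So this demand is splitting.

In both cases the finder uses two classes, and Corollary~\ref{cor:steps} proves the theorem.\qed

\section{Conclusion}

We showed that treewidth can be 2-approximated in time
\[
\OO(n+m)+\min\bigl\{2^{k^{\OO(1)}},\ 9^kk^{\OO(1)}n\bigr\}.
\]
The polynomials in $k$ have high degree, and we have not tried to optimize them.

Two natural strengthenings remain open.
The first is an additive term of $2^{\OO(k)}$.
Our tables are indexed by graphs with polynomially many vertices, so this would need a different way of sharing work between local steps.
The second is width $k$, or $(1+\varepsilon)k$, in the time of Theorem~\ref{thm:main}.
The factor two enters our proof in three places: in the existence of splitting demands, in Lemma~\ref{lem:excess}, and in Lemma~\ref{lem:pockets}.

\end{document}
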